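# BOREL MAPS OF UNBOUNDED CLASS

Claude

*Autonomous unpublished manuscript*

We show in this note that, if a measurable cardinal is consistent, then a Borel map between metric spaces can fail to belong to any one level of the Borel hierarchy. The example has discrete range and lives in a ccc extension of the minimal extender model with a measurable cardinal.

**Definition.** In a metric space, the $\Sigma^0_1$ sets are the open sets and the $\Pi^0_\alpha$ sets are the complements of the $\Sigma^0_\alpha$ sets. For $1<\alpha<\omega_1$, the $\Sigma^0_\alpha$ sets are the countable unions of sets from $\bigcup_{\beta<\alpha}\Pi^0_\beta$. A map $f:X\to Y$ is *Borel* if $f^{-1}(U)$ is Borel for each open $U$. It is of *bounded class* if for a single $\alpha<\omega_1$ all of these sets are $\Sigma^0_\alpha$.

A. H. Stone asked whether every Borel map between metric spaces is of bounded class. The consistency of a counterexample is Problem 7.13 of Miller [96]. The answer to Stone's question is yes if $Y$ is separable, if $X$ is complete (Hansell [74]), or if $f$ is a Borel isomorphism (Fremlin-Hansell-Junnila [83]). Fleissner [79] obtained from a supercompact cardinal a model in which it is always yes. As far as we know, no counterexample has been obtained under any hypothesis.

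The strongest general restriction is due to Fremlin-Hansell-Junnila [83]; see also Preiss [74].

**Proposition 1.** If some Borel map between metric spaces is not of bounded class, then there is an inner model with a measurable cardinal.

**Proof.** The range has a $\sigma$-discrete base. So there is a disjoint family $\langle B_j\mid j\in K\rangle$ in the domain whose unions $B(A)=\bigcup_{j\in A}B_j$ are all Borel, but of unbounded class. Let $I$ consist of those $A\subseteq K$ for which the sets $B(A')$, $A'\subseteq A$, are of bounded class. This is a proper $\sigma$-ideal containing the singletons.

If $I$ is not $\omega_1$-saturated, there are disjoint sets $A_\alpha$, $\alpha<\omega_1$, with $B(A_\alpha)\notin\Sigma^0_{1+\alpha}$. Choose $Z_n\subseteq\omega_1$, $n<\omega$, so that every singleton is an intersection of some of the $Z_n$. Then each $B(A_\alpha)$ is an intersection of some of the countably many Borel sets $B(\bigcup_{\beta\in Z_n}A_\beta)$. This bounds their classes, a contradiction. So $I$ is $\omega_1$-saturated, and Solovay [71] gives the inner model. ⊣

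We prove that this restriction is exact.

**Theorem 2.** The following are equiconsistent over ZFC.

(a) There is a measurable cardinal.

(b) There is a Borel map from a metric space to a discrete space which is not of bounded class.

Our method comes from Friedman [95]. There information is coded through a tower of generic sets, and a condition forcing a $\Pi_m$ statement still forces it when cut down to the lowest levels of the tower. So the generic can be altered at a high level without disturbing statements of low complexity, and predicates coded at higher and higher levels are all definable, but with no bound on their complexity. We do the same with the Borel hierarchy in place of the Lévy hierarchy.

For Borel sets in separable spaces, such towers and their truncation go back to the $\alpha$-forcing of Miller [79], a relative of the forcing of Steel [78]. Chapman [26] extends them to generalized Baire spaces. Our coding is a nonseparable form of Miller's.

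The difficulty is that the preimage of *every* set in the final model must be Borel, while the coding must not lower the classes of the sets already coded. The next definition isolates what is needed for this. First we force with such a space given, and then we use fine structure to produce one.

Assume GCH, and let $D$ be a normal measure on $\kappa$. Put $\Lambda=\kappa^+$ and $\chi=\kappa^{+++}$. Give $\Lambda^\omega$ its usual metric, with basic clopen sets $[\nu]$ for $\nu\in\Lambda^{<\omega}$.

**Definition.** Let $X\subseteq\Lambda^\omega$ and $f:X\to\kappa$. The pair $(X,f)$ is *suitable* if the following hold.

(I) For every $h:\kappa\to\omega_1$ there is $r:\Lambda^{<\omega}\to\omega_1$ such that each $x\in X$ satisfies $h(f(x))<r(x\restriction n)$ for some $n$.

(II) For every $a\in H(\chi)$ there are a countable $N\prec H(\chi)$ with $a\in N$, and a point $x\in X$, such that:

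- $\operatorname{ran}(x)\subseteq N$;
- $f(x)$ belongs to every set in $D\cap N$;
- every $y\in X\setminus\{x\}$ with $\operatorname{ran}(y)\subseteq N$ belongs to $N$.

Fix a suitable pair. For $1\le\gamma<\omega_1$ fix a forest $T_\gamma$, whose nodes are natural numbers and carry positive ordinal ranks, as follows. There are infinitely many *top* nodes, each of rank $\gamma$. Nodes of rank $1$ have no children. A node of rank $\rho+1>1$ has infinitely many children, all of rank $\rho$. The ranks of the children of a node of limit rank $\rho$ form a strictly increasing $\omega$-sequence with limit $\rho$. Note that a node of rank $>\beta$ has only finitely many children of rank $<\beta$.

Conditions in our forcing $P$ are finite sets of *atoms*, ordered by reverse inclusion. Each atom has a *stage* $\alpha<\omega_1$, and $P_\alpha$ is the set of conditions all of whose atoms have stage $<\alpha$. We define these notions by induction on $\alpha$.

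A *task* of stage $\alpha$ is a pair $t=(\alpha,e)$, where $e$ assigns a countable subset of $P_\alpha$ to each $j<\kappa$. The task is *small* if $\{j\mid e(j)\ne\emptyset\}\notin D$. Its *height* $\gamma(t)$ is $1$ if it is small, and $\alpha+1$ otherwise. The atoms of stage $\alpha$ are of three kinds:

- *Cohen atoms* $(\alpha,j,b)$, where $j<\kappa$ and $b<2$;
- *promises* $(t,s,y)$, where $t$ is a task of stage $\alpha$, $s\in T_{\gamma(t)}$ and $y\in X$;
- *bits* $(t,s,\nu,b)$, where $t$ is a task of stage $\alpha$, $s\in T_{\gamma(t)}$ has rank $1$, $\nu\in\Lambda^{<\omega}$ and $b<2$.

The following pairs of atoms are in *conflict*:

(i) two Cohen atoms, or two bits, which differ only in $b$;

(ii) promises $(t,s,y)$ and $(t,s',y)$, where $s'$ is a child of $s$;

(iii) a promise $(t,s,y)$ and a bit $(t,s,\nu,1)$, where $\nu\subset y$.

A *condition* is a finite set $p$ of atoms without conflicts, such that whenever $(t,s,y)\in p$, with $t=(\alpha,e)$ and $s$ a top node, some member of $e(f(y))$ is a subset of $p$. We say that this member *justifies* the promise.

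Two conditions are compatible iff their union has no conflicts, and the union is then a condition. By GCH, $P\in H(\chi)$.

**Lemma 3.** $P$ is ccc.

**Proof.** Call $p$ *$n$-full* if every bit in $p$ has $|\nu|\le n$, and $(t,s,y\restriction m,0)\in p$ whenever $m\le n$, $(t,s,y)\in p$ and $s$ has rank $1$. Every condition has an extension which is $n$-full for some $n$.

Let the *sites* of the atoms $(\alpha,j,b)$, $(t,s,y)$ and $(t,s,\nu,b)$ be $(\alpha,j)$, $(t,y)$ and $(t,s,\nu)$ respectively. Each site carries only countably many atoms. So by the $\Delta$-system lemma, among uncountably many $n$-full conditions there are two which have the same atoms at every site that both use. Conflicts of types (i) and (ii) occur within one site, so these two conditions have none. By fullness, a conflict of type (iii) would yield one of type (i). ⊣

Let $G$ be $P$-generic and $\Gamma=\bigcup G$. For a task $t=(\alpha,e)$ put
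$$A_t=\{j<\kappa\mid e(j)\cap G\ne\emptyset\},\qquad U(t,s)=\{y\in X\mid (t,s,y)\in\Gamma\}.$$

**Lemma 4.** $f^{-1}(A_t)$ is $\Sigma^0_{\gamma(t)+1}$ in $X$.

**Proof.** Suppose that $(t,s,y)\notin p$. We can extend $p$ by an atom which *blocks* this promise, as follows. If $s$ has rank $1$, add the bit $(t,s,y\restriction n,1)$, with $n$ so large that no conflict arises. Otherwise add $(t,s',y)$, where $s'$ is a child of $s$ such that $p$ mentions neither $s'$ nor any of its children.

Hence $\Gamma$ contains either the promise or an atom blocking it, and not both. So $U(t,s)$ is closed if $s$ has rank $1$, and otherwise it is the complement of the union of the $U(t,s')$ over the children $s'$ of $s$. By induction, $U(t,s)$ is $\Pi^0_\rho$, where $\rho$ is the rank of $s$.

If $s$ is a top node and $y\in U(t,s)$, then the justification of this promise belongs to $G$, so $f(y)\in A_t$. Conversely, any extension of a member of $e(f(y))$ can be extended further by a promise $(t,s,y)$ at an unused top node $s$. Thus $f^{-1}(A_t)$ is the union of the $U(t,s)$ over the top nodes $s$. ⊣

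**Lemma 5.** In $V[G]$, $f^{-1}(A)$ is Borel for every $A\subseteq\kappa$.

**Proof.** By Lemma 3 there is $e\in V$, assigning a countable subset of $P$ to each $j<\kappa$, such that $A=\{j\mid e(j)\cap G\neq\emptyset\}$. Let $h(j)$ be the least $\alpha$ with $e(j)\subseteq P_\alpha$. Let $e_\alpha$ agree with $e$ on $h^{-1}(\alpha)$ and take the value $\emptyset$ elsewhere. Then $t_\alpha=(\alpha,e_\alpha)$ is a task, and $A_{t_\alpha}=A\cap h^{-1}(\alpha)$.

As $D$ is $\kappa$-complete, $h^{-1}(\alpha^*)\in D$ for some $\alpha^*$. For $\alpha\ne\alpha^*$ the task $t_\alpha$ is small, so $f^{-1}(A_{t_\alpha})$ is $\Sigma^0_2$ by Lemma 4. Take $r$ for $h$ as in (I), and put
$$F_\nu=\bigcup\{f^{-1}(A_{t_\alpha})\mid \alpha<r(\nu),\ \alpha\ne\alpha^*\}.$$
This is a countable union, so it is $\Sigma^0_2$. By (I),
$$f^{-1}(A)=f^{-1}(A_{t_{\alpha^*}})\ \cup\ \bigcup_{n<\omega}\ \bigcup_{\nu\in\Lambda^n}([\nu]\cap F_\nu).$$
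The first set is Borel by Lemma 4. For fixed $n$ the sets $[\nu]$, $\nu\in\Lambda^n$, form a clopen partition, so the union over $\nu\in\Lambda^n$ is $\Sigma^0_2$. ⊣

Let $C_\alpha=\{j<\kappa\mid(\alpha,j,1)\in\Gamma\}$.

**Lemma 6.** For $1\le\alpha<\omega_1$, the set $f^{-1}(C_\alpha)$ is not $\Sigma^0_\alpha$ in $X$.

**Proof.** Suppose that $p_0\Vdash f^{-1}(C_\alpha)=\dot B$, where $\dot B\in H(\chi)$ is a name for a $\Sigma^0_\alpha$ subset of $X$. Apply (II) to get $N$ and $x$, with $P,X,f,D,\alpha,p_0,\dot B\in N$. Put $i=f(x)$. Since $D$ is nonprincipal, $i\notin N$, and so $x\notin N$. All initial segments of $x$ belong to $N$. A point of $X$ outside $N\cup\{x\}$ has only finitely many initial segments in $N$.

We assign a *level* to each atom. Atoms of stage $<\alpha$ and atoms in $N$ have level $0$. If $t\in N$ has stage $\ge\alpha$, the level of $(t,s,x)$ is the rank of $s$. All other atoms have level $\infty$. A condition has level $<\beta$ if all its atoms do. Let $(p)_\beta$ be the set of atoms of $p$ of level $\le\beta$.

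If $1\le\beta\le\alpha$ then $(p)_\beta$ is a condition. To see this, consider a promise $(t,s,y)\in(p)_\beta$ at a top node, where $t=(\alpha',e)$.

- If $\alpha'<\alpha$, its justification consists of atoms of stage $<\alpha$.
- If the promise is in $N$, then the countable set $e(f(y))$ is a subset of $N$, so the justification consists of atoms in $N$.
- Otherwise $y=x$, $t\in N$ and $\alpha'\geq\alpha$. As $\gamma(t)\le\beta\le\alpha$, the task $t$ is small. But then $e(i)=\emptyset$ by (II), so the promise cannot belong to any condition.

**Claim 1.** Let $1\le\beta\le\alpha$. Every $p$ has an extension $p'$ such that any condition of level $<\beta$ which is compatible with $(p')_\beta$ is compatible with $p'$.

**Proof of Claim 1.** We obtain $p'$ in two steps, each adding finitely many atoms.

(1) For each $(t,s,x)\in p$ with $s$ of rank $>\beta$, and each child $s'$ of $s$ of rank $<\beta$, add an atom blocking $(t,s',x)$, as in Lemma 4. If $t\in N$, the new atom has level $<\beta$. No promises at nodes of rank $>\beta$ are added.

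(2) For each promise $(t,s,y)$ now present, with $s$ of rank $1$ and $y\notin N\cup\{x\}$, add the bits $(t,s,\nu,0)$ for all initial segments $\nu$ of $y$ which belong to $N$.

Suppose that an atom $a$ of level $<\beta$ conflicts with an atom $a'\in p'\setminus(p')_\beta$. It suffices to show that $a$ also conflicts with an atom of $(p')_\beta$. The atoms $a,a'$ have the same stage, which must be $\ge\alpha$. So either $a\in N$, or $a$ is a promise about $x$ whose task is in $N$.

The conflict is not of type (i), since then $a\in N$ and so $a'\in N$.

Suppose it is of type (ii). Again $a\in N$ would imply $a'\in N$. So $a=(t,s',x)$ and $a'=(t,s,x)$, where $s'$ has rank $<\beta$ and $s$ has rank $>\beta$. Then $s'$ is a child of $s$, and step (1) provides the required atom.

Suppose it is of type (iii). If $a$ were the promise, then all initial segments of its point would be in $N$, and so $a'\in N$. Thus $a=(t,s,\nu,1)\in N$ and $a'=(t,s,y)$, with $\nu\subset y$. As $a'$ has level $>1$, we have $y\notin N\cup\{x\}$. Step (2) provides the atom $(t,s,\nu,0)$, which has level $0$. ⊣ (Claim 1.)

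**Claim 2.** Let $1\le\beta\le\alpha$, and let $\dot F\in N$ be a name for a $\Sigma^0_\beta$ subset of $X$. If $p\Vdash x\in\dot F$, then $p$ is compatible with a condition of level $<\beta$ which forces $x\in\dot F$.

**Proof of Claim 2.** We use induction on $\beta$. For $\beta=1$, we may extend $p$ so that it forces $[x\restriction n]\cap X\subseteq\dot F$ for some $n$. The parameters of this statement are in $N$. So it is decided by a maximal antichain in $N$, which by Lemma 3 is a subset of $N$. Take a member of that antichain compatible with $p$.

For $\beta>1$, let $\langle\beta_k\mid k<\omega\rangle\in N$ list each ordinal in $[1,\beta)$ infinitely often. In $N$ choose names $\dot F_k$ for $\Sigma^0_{\beta_k}$ sets such that $\dot F=\bigcup_k(X\setminus\dot F_k)$ is forced. Extend $p$ to force $x\notin\dot F_k$ for some $k$, and then to $p'$ as in Claim 1 for $\beta_k$.

We claim that $(p')_{\beta_k}\Vdash x\notin\dot F_k$. If not, then by induction $(p')_{\beta_k}$ is compatible with a condition of level $<\beta_k$ forcing $x\in\dot F_k$. That condition is compatible with $p'$, which is absurd. So $(p')_{\beta_k}$ is as required. ⊣ (Claim 2.)

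We now alter the generic at $i$. The condition $p_0\cup\{(\alpha,i,1)\}$ forces $x\in\dot B$. By Claim 2 it is compatible with some $q$ of level $<\alpha$ which forces $x\in\dot B$. The atom $(\alpha,i,1)$ has level $\infty$, so it belongs to neither $p_0$ nor $q$. Hence $p_0\cup q\cup\{(\alpha,i,0)\}$ is a condition. It forces both $x\in\dot B$ and $f(x)\notin C_\alpha$, contrary to the choice of $p_0$. ⊣

Lemmas 3, 5 and 6 give:

**Theorem 7.** Assume GCH. If $(X,f)$ is suitable, then in a ccc extension $f$ is a Borel map from $X$ to the discrete space $\kappa$ which is not of bounded class. ⊣

It remains to find a suitable pair. From now on $V=L[E]$ is the minimal extender model with a measurable cardinal, with Jensen's indexing (see Zeman [02]). This inner model exists if there is a measurable cardinal, and it satisfies GCH.

Let $\kappa$ be its measurable cardinal and $D$ the least normal measure on $\kappa$ in the canonical wellordering. We write $J_\beta$ for the levels of $L[E]$, always with the predicate $E$, and $\rho_n$ for projecta, $\rho_0$ being the ordinal height. All levels are sound, and $J_\theta$ has universe $H(\theta)$ for uncountable cardinals $\theta$. The set of elements definable in $Q$ from parameters in $Z$ is denoted by $\operatorname{Hull}^Q(Z)$.

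Every extender on $E$ is generated by its critical point $\mu$, and so has index $<\mu^{++}$. Thus for an uncountable limit cardinal $\xi$:

$(*)$ No $E_\nu$ with $\nu\ge\xi$ has critical point $<\xi$. In particular $E_\nu=\emptyset$ if $\nu=\xi$, or if $\xi$ is the largest cardinal of $J_\nu$.

Suppose that $\xi<\gamma<\xi^+$ and that $J_\gamma$ is a model of $ZF^-$ with largest cardinal $\xi$. The *collapsing level* of $\gamma$ is the unique level $R$ such that $\gamma=(\xi^+)^R\in R$ and $\rho_\omega(R)=\xi$.

We use two standard facts of fine structure. See Zeman [02], and Schimmerling-Zeman [04], where they are combined in this form in the proof of $\square$.

**Condensation.** Let $R$ be a level and $\bar R$ a sound premouse of the same type. Let $\sigma:\bar R\to R$ be $\Sigma_0^{(n)}$-preserving and cardinal preserving, with critical point $\nu\ge\rho_{n+1}(\bar R)$. If $E_\nu=\emptyset$, then $\bar R$ is a level.

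**Interpolation.** Let $R$ be the collapsing level of $\gamma$, with $\rho_{n+1}(R)=\xi<\rho_n(R)$. Assume that the top extender of $R$, if any, has critical point $\ge\xi$. Let $M\prec J_\chi$ be countable, with $R,\xi\in M$ and $\delta=\sup(M\cap\gamma)<\gamma$. Let $\bar R$ be the transitive collapse of $M\cap R$. Then there are a sound premouse $\tilde R$ of the same type as $R$, and $\Sigma_0^{(n)}$-preserving maps $\bar R\to\tilde R\to R$, such that:

- $\delta=(\xi^+)^{\tilde R}$ and $\rho_{n+1}(\tilde R)=\xi<\rho_n(\tilde R)$;
- the first map sends $\rho_n(\bar R)$ cofinally into $\rho_n(\tilde R)$;
- the second map is cardinal preserving and has critical point $\delta$.

**Definition.** Let $\xi\le\kappa$ be an uncountable limit cardinal. A passive premouse $H\models ZF^-$ is *$\xi$-minimal* if $J_\xi$ is a proper initial segment of $H$, $(\xi^+)^H$ exists in $H$, and $H=\operatorname{Hull}^H(\xi)$. We write $\delta(H)=(\xi^+)^H$, and $H^+$ for the next $J$-structure above $H$.

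**Lemma 8.** Let $H$ be $\xi$-minimal.

(a) $H^+$ is sound, $\rho_1(H^+)=\xi$, and $\delta(H)=(\xi^+)^{H^+}$.

(b) If $H$ embeds elementarily into a passive level with critical point $\xi$ or $\delta(H)$, then $H$ and $H^+$ are levels.

**Proof.** (a) By Separation in $H$, the structures $H$ and $H^+$ have the same subsets of $\xi$. This gives the last assertion. Let $o$ be the height of $H$. Then $H^+$ is the $\Sigma_1$-hull of $\xi\cup\{o\}$, so $\rho_1(H^+)\le\xi$. No projectum is below $\xi$, because $H$ contains all bounded subsets of $\xi$.

Let $Y$ be the $\Sigma_1$-hull in $H^+$ of $\xi$ together with the standard parameter. If $Y\subseteq H$, the $\Sigma_1$-theory of these generators would be definable over $H$. It would then belong to $H^+$, which is impossible. So $Y$ contains an ordinal $\ge o$, and hence $o$ itself. Thus $Y=H^+$.

(b) An elementary embedding $H\to Q$ extends to a cofinal $\Sigma_0$-preserving, hence $\Sigma_1$-preserving, map $H^+\to Q^+$. Apply Condensation, using (a) and $(*)$. ⊣

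So if a level $H$ is $\xi$-minimal, then $H^+$ is the collapsing level of $\delta(H)$. In particular $H$ is definable from $\delta(H)$. The next lemma is a form of the argument by which Jensen [72] obtained nonreflecting stationary sets in $L$.

**Lemma 9.** Let $H$ be a $\xi$-minimal level and $\delta=\delta(H)$. Let $M\prec J_\chi$ be countable, with $\xi\in M$. If $M\cap\delta$ is cofinal in $\delta$ and $M$ meets $[\delta,\xi^+)$, then $H\in M$.

**Proof.** Let $\gamma=\min(M\setminus\delta)$. It suffices to show that $\gamma=\delta$, so suppose that $\gamma>\delta$. Then $\delta=\sup(M\cap\gamma)$, the cofinality of $\gamma$ is uncountable, and $M\cap J_\gamma\subseteq J_\delta$.

First we show that $J_\delta\prec J_\gamma$. Assume that $J_\delta\prec_{\Sigma_k}J_\gamma$. Let $\psi(y,z)$ be $\Pi_k$ and let $\alpha\in M\cap\delta$. As $J_\delta\models ZF^-$, there is $\eta\in M\cap\delta$ such that every $z\in J_\alpha$ with a $\psi$-witness $y$ in $J_\delta$ has one in $J_\eta$. The same $\eta$ works for $J_\gamma$. For otherwise a counterexample $z$, together with a witness for it, could be found in $M\cap J_\gamma\subseteq J_\delta$. Since $\alpha$ can be arbitrarily large below $\delta$, we get $J_\delta\prec_{\Sigma_{k+1}}J_\gamma$.

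Thus $J_\gamma$ is a model of $ZF^-$ with largest cardinal $\xi$. Let $R\in M$ be the collapsing level of $\gamma$, with $\rho_{n+1}(R)=\xi<\rho_n(R)$. By $(*)$ we can apply Interpolation and then Condensation. The resulting $\tilde R$ is a level, and so it is the collapsing level of $\delta$. Hence $\tilde R=H^+$, and $n=0$ by Lemma 8(a).

Now $\bar R$ maps cofinally into $H^+$, which has a largest limit ordinal. So $\bar R$ has a largest limit ordinal, and therefore so does $R$. Thus $R$ is a successor level, and is the union of an $\omega$-chain of its elements in the $S$-hierarchy. By soundness, the $\Sigma_1$ Skolem function of $R$, with the standard parameter, maps a subset of $\omega\times\xi$ onto $\gamma$. Restricting its witnesses to one member of the chain gives a function in $R$, whose values below $\gamma=(\xi^+)^R$ are bounded in $\gamma$. So $\gamma$ has cofinality $\omega$, a contradiction. ⊣

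**Theorem 10.** In $L[E]$ there is a suitable pair.

**Proof.** Call a $\kappa$-minimal level $Q$ *marked* if, in $Q$, $\kappa$ is the least measurable cardinal and $D\cap Q$ is the least normal measure on $\kappa$. For marked $Q$ define:

- $N_Q=\operatorname{Hull}^Q(\emptyset)$;
- $x_Q$, the least enumeration in type $\omega$ of $N_Q\cap\delta(Q)$;
- $i_Q$, the least element of $\bigcap(D\cap N_Q)$.

Each ordinal below $\delta(Q)$ is in the range of some function $\kappa\to\delta(Q)$ in $N_Q$. So $\operatorname{ran}(x_Q)$ is cofinal in $\delta(Q)$, and $x_Q$ determines $Q$. Let $X$ be the set of all $x_Q$, and put $f(x_Q)=i_Q$.

For $g:\kappa\to\omega_1$, write $\lim g$ for the value which $g$ takes on a set in $D$. By the normality of $D$ and the definition of $i=i_Q$, we have:

(A) $i$ is inaccessible.

(B) $F[i]\subseteq i$ for each $F:\kappa\to\kappa$ in $N_Q$.

(C) If $F\in N_Q$ is a $\kappa$-sequence of functions from $\kappa$ to $\omega_1$, then $F(\alpha)(i)=\lim F(\alpha)$ for all $\alpha<i$.

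Indeed, each of these says that $i$ belongs to a certain set in $D\cap N_Q$. For (C) this set is a diagonal intersection.

**Claim.** Let $Q$ be marked, and let $M\prec J_\chi$ be countable with $\operatorname{ran}(x_Q)\subseteq M$. Then $h(i_Q)\in M$ for every $h:\kappa\to\omega_1$ in $M$.

**Proof of Claim.** Write $i=i_Q$. We may assume that $i\notin M$. Each element of $N_Q\cap J_{\delta(Q)}$ belongs to $M$, since its position in the canonical wellordering is an ordinal in $\operatorname{ran}(x_Q)$. This applies in particular to the functions $F$ in (B) and (C).

Let $\xi=\min(M\setminus i)$. Then $i<\xi\le\kappa$ and $M\cap\xi\subseteq i$. If there were a largest cardinal below $\xi$, it would lie in $M$ and so be less than $i$, contrary to (A). So $\xi$ is a limit cardinal.

Next, $\operatorname{Hull}^Q(\xi)\cap\kappa=\xi$. For each ordinal in this set has the form $F(\alpha)$, with $\alpha<\xi$ and $F$ as in (B). If $F(\alpha)\ge\xi$ for some $\alpha<\xi$, then there is such an $\alpha$ in $M$. This $\alpha$ is less than $i$, contrary to (B).

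Let $\pi:H\to Q$ invert the transitive collapse of $\operatorname{Hull}^Q(\xi)$. Either $\xi=\kappa$ and $H=Q$, or $\pi$ has critical point $\xi$ and $\pi(\xi)=\kappa$. By Lemma 8(b), $H$ is a $\xi$-minimal level.

For $\nu\in\operatorname{ran}(x_Q)\setminus\kappa$, let $g_\nu\in N_Q$ be the least bijection from $\kappa$ onto $\nu$. Then $\pi^{-1}(\nu)$ is the order type of $g_\nu[\xi]$, and so belongs to $M$. Hence $M\cap\delta(H)$ is cofinal in $\delta(H)$.

Suppose that $h\restriction\xi\notin H$. Then the index of the first level containing $h\restriction\xi$ lies in $M\cap[\delta(H),\xi^+)$. By Lemma 9, $H\in M$. But $i$ is definable from $H$: it is the least ordinal belonging to every set in $\pi^{-1}(D\cap Q)$ which is definable in $H$, and $\pi^{-1}(D\cap Q)$ is the least normal measure of $H$ on $\xi$. So $i\in M$, contrary to assumption.

Therefore $h\restriction\xi\in H$. The function $\pi(h\restriction\xi)$ extends $h\restriction\xi$. It has the form $F(\alpha)$, with $\alpha<\xi$ and $F$ as in (C). Since $F,h,\xi\in M$, there is $\alpha\in M\cap\xi$ with $F(\alpha)\restriction\xi=h\restriction\xi$. Then $\alpha<i$, and by (C),
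$$h(i)=F(\alpha)(i)=\lim F(\alpha)\in M.$$
⊣ (Claim.)

We verify (I). Given $h$, put
$$r(\nu)=\sup\big(\omega_1\cap\operatorname{Hull}^{J_\chi}(\{h\}\cup\operatorname{ran}(\nu))\big).$$
For $x\in X$, the union of these hulls over the initial segments $\nu$ of $x$ is a model $M$ as in the Claim. So one of the hulls contains $h(f(x))$, and $h(f(x))<r(x\restriction n)$ for some $n$.

We verify (II), with $N\prec J_\chi$. Suppose that this fails, and let $a$ be the least counterexample. Put $\theta=\chi^+$. Then $a$ is definable in $J_\theta$ without parameters.

Let $Q$ be the transitive collapse of $\operatorname{Hull}^{J_\theta}(\kappa)$. It is $\kappa$-minimal, and the inverse of the collapse has critical point $\delta(Q)$. By Lemma 8(b), $Q$ is a level. The collapse fixes the subsets of $\kappa$ in its domain, so $Q$ is marked.

Let $N=\operatorname{Hull}^{J_\theta}(\emptyset)\cap J_\chi$ and $x=x_Q$. Then $a\in N\prec J_\chi$, $N\cap\kappa^+=\operatorname{ran}(x)$ and $D\cap N=D\cap N_Q$. So the first two clauses of (II) hold.

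For the third, suppose that $y=x_{Q'}\ne x$ and $\operatorname{ran}(y)\subseteq N$. Then $\delta(Q')<\delta(Q)$. So $N$ is cofinal in $\delta(Q')$ and meets $[\delta(Q'),\kappa^+)$. Lemma 9 gives $Q'\in N$, and hence $y\in N$. Thus $a$ is not a counterexample after all. ⊣

**Proof of Theorem 2.** Given (a), pass to $L[E]$ and apply Theorems 10 and 7 to obtain a model of (b). Given (b), Proposition 1 yields a model of (a). ⊣

**Remark 1.** By Proposition 1, Stone's question has a positive answer in $L$. So, relative to a measurable cardinal, the question is independent of ZFC.

**Remark 2.** The proof of Lemma 5 shows that $f^{-1}(A)$ is $F_\sigma$ whenever $A$ is disjoint from a set in $D$. Thus the restriction of $f$ to $f^{-1}(\xi)$ has $F_\sigma$ preimages for every $\xi<\kappa$. The unboundedness first appears at $\kappa$ itself.

**Questions.** (a) Does every model of ZFC with a measurable cardinal have a forcing extension containing a Borel map of unbounded class? (b) Can such a map exist when the continuum is real-valued measurable?

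## References

Chapman, N. [26] Ranked forcing and the length of generalized Borel hierarchies, arXiv:2603.07377.

Fleissner, W. [79] An axiom for nonseparable Borel theory, Trans. Amer. Math. Soc. 251.

Fremlin, D., Hansell, R. and Junnila, H. [83] Borel functions of bounded class, Trans. Amer. Math. Soc. 277.

Friedman, S. D. [95] Strict genericity, arXiv preprint, September 1995.

Hansell, R. [74] On Borel mappings and Baire functions, Trans. Amer. Math. Soc. 194.

Jensen, R. [72] The fine structure of the constructible hierarchy, Ann. Math. Logic 4.

Miller, A. [79] On the length of Borel hierarchies, Ann. Math. Logic 16.

Miller, A. [96] Some interesting problems, arXiv:math/9604209.

Preiss, D. [74] Completely additive disjoint system of Baire sets is of bounded class, Comment. Math. Univ. Carolinae 15.

Schimmerling, E. and Zeman, M. [04] Characterization of $\square_\kappa$ in core models, J. Math. Logic 4.

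Solovay, R. [71] Real-valued measurable cardinals, Proc. Sympos. Pure Math. 13, Part I.

Steel, J. [78] Forcing with tagged trees, Ann. Math. Logic 15.

Zeman, M. [02] *Inner Models and Large Cardinals*, de Gruyter.
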